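\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\CoS}{\mathit{CoS}}
\newcommand{\CoPS}{\mathit{CoPS}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The Cost of Stability in Multi-Sided Markets and the\\
Integrality Gap of Weighted $k$-Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A basic problem in combinatorial optimization is to find a heaviest set that is
independent in each of $k$ given matroids. Its natural linear relaxation is exact
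for two matroids, and Lee, Sviridenko and Vondr\'ak conjectured that in general
its integrality gap is at most $k-1$. The conjecture was known to hold for
$k\le 3$; for larger $k$, the best bound was $k-1+1/k$.

We prove the conjecture for every $k\ge 2$. The bound is attained whenever $k-1$
is a prime power. We view the gap as a \emph{cost of stability}, namely, the least
external payment that makes the agents in a market accept a common outcome. We
show that in every $k$-sided market with substitutable valuations this payment is
at most $k-2$ times the optimal welfare. Such markets can be simplified one project
at a time, which leads to a short inductive proof.

The proof yields a deterministic polynomial-time algorithm with the same
guarantee. It also shows that the elements kept by the basic one-pass algorithm of
Garg, Jordan and Svensson contain a $k$-approximate solution for any number $k$ of
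matroids.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many economic activities need several parties of different kinds. A shipment may
involve a producer, a carrier and a retailer, each of whom can take on only some
combinations of jobs. When there are two kinds of parties, and each party regards
the jobs as substitutes, prices suffice to coordinate them: there are payments
under which everybody's favorite set of jobs fits into one efficient
plan~\cite{KC82,Mur03}. With three or more kinds, such prices need not exist.
Whatever plan and prices are announced, somebody may prefer to do something else.

Bachrach et al.~\cite{cos} proposed to measure instability by the amount of money
needed to remove it. They defined the \emph{cost of stability} of a coalitional
game as the smallest subsidy that makes its core nonempty, and expressed it as the
value of a linear program. To bound this value, they take an optimal dual solution,
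move weight away from pairs of sets until its support has a rigid structure, and
finish by counting. We relate their notion to a question about matroids.

In the \emph{weighted $k$-matroid intersection problem}, we are given $k$ matroids
on a common weighted ground set, and we look for a heaviest set that is independent
in all of them. The natural relaxation maximizes the weight over the intersection
of the $k$ matroid polytopes. Its \emph{integrality gap} is the worst-case ratio
between the fractional and the integral optimum. Edmonds~\cite{Edm70} proved that
the gap is $1$ for $k=2$. For general $k$, the greedy algorithm shows that it is at
most $k$, and affine planes show that it is at least $k-1$ when $k-1$ is a prime
power. Lee, Sviridenko and Vondr\'ak~\cite{LSV13} conjectured that it never exceeds
$k-1$; see also~\cite{LOSZ20,ABGK25}. This was known for partition
matroids~\cite{FKS93}, for unit weights~\cite{LRS11}, and for
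$k=3$~\cite{LOSZ20}. To our knowledge, the best general bound for $k\ge4$ is
$k-1+1/k$, obtained recently by Cong and Zhao~\cite{CZ26}.

Our main result (Theorem~\ref{thm:gap}) is that the conjecture holds for all $k$.
We regard the matroids as agents and the elements as joint projects. The difference
between the fractional and the integral optimum is then exactly the least subsidy
with which prices can support an efficient plan. By moving weight in an optimal dual
solution and counting, we find a project whose fractional value is either $0$ or at
least $1/(k-1)$. With unit weights one could simply accept a project of the latter
kind. With general weights this fails, since a light project may block heavy ones.
We therefore remove the project \emph{without deciding its fate}, and change the
valuations of its participants so that they account for the option of carrying it
out later. The new valuations are no longer given by weighted matroids on the
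remaining projects. However, they are still substitutable, and this is all that the
first step needs. We thus obtain a bound for all markets with substitutable
valuations, and the conjecture is a special case.

Section~\ref{sec:prelim} collects the background on games, matroids and valuations.
In Section~\ref{sec:cos}, we define our markets, bound their cost of stability, and
turn the proof into an algorithm. In Section~\ref{sec:matroids}, we derive the
conjecture and give an application to streaming algorithms.
Section~\ref{sec:related} discusses earlier work, including the origins of the ideas
that we use, and Section~\ref{sec:concl} concludes.

\section{Preliminaries}\label{sec:prelim}

For a vector $x\in\R^E$ and a set $S\subseteq E$, we put $x(S)=\sum_{e\in S}x_e$.
The characteristic vector of $S$ is $\one_S$. We abbreviate $\one_{\{e\}}$,
$S\cup\{e\}$ and $S\setminus\{e\}$ to $\one_e$, $S+e$ and $S-e$. All ground sets are
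finite, and $k\ge2$ is an integer.

\begin{definition}[\cite{cos}]
A \emph{coalitional game} $G=(I,v)$ consists of a set $I$ of agents and a function
$v:2^I\to\R_{\ge0}$ with $v(\emptyset)=0$. A payoff vector $p\in\R_{\ge 0}^I$ is
\emph{stable} if $p(C)\ge v(C)$ for all $C\subseteq I$. The \emph{cost of stability}
$\CoS(G)$ is the minimum of $p(I)-v(I)$ over all stable $p$.
\end{definition}

We assume familiarity with independent sets, circuits and closures in matroids. If
$M$ is a matroid on $E$ with rank function $r$, its \emph{polytope} is
\[
P(M)=\{x\in\R^E_{\ge0}\mid x(A)\le r(A)\text{ for all }A\subseteq E\}.
\]

\begin{theorem}[Edmonds~\cite{Edm70}]\label{thm:edmonds}
The polytope $P(M)$ is the convex hull of the characteristic vectors of the
independent sets of $M$.
\end{theorem}

We describe preferences by set functions $f:2^X\to\R\cup\{-\infty\}$. A set $S$ is
\emph{feasible} for $f$ if $f(S)$ is finite.

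\begin{definition}\label{def:exchange}
The function $f$ has the \emph{exchange property} if, for all feasible $S,T$ and all
$e\in S\setminus T$, we have
\[
f(S')+f(T')\ge f(S)+f(T),
\]
where either $(S',T')=(S-e,\,T+e)$, or $(S',T')=(S-e+e',\,T+e-e')$ for some
$e'\in T\setminus S$. If, in addition, $f(\emptyset)=0$, we call $f$ a
\emph{substitutable valuation}.
\end{definition}

Observe that $\one_{S'}+\one_{T'}=\one_S+\one_T$ in both cases. Functions with the
exchange property are known as M$^\natural$-concave functions~\cite{Mur03}, and the
property is equivalent to the gross substitutes condition~\cite{KC82,FY03}. The
following facts are standard. We include their proofs to keep the paper
self-contained.

\begin{proposition}\label{prop:basic}
\leavevmode
\begin{enumerate}
\item[(a)] Let $M$ be a matroid on $X$ and let $w\in\R^X$. The function that equals
$w(S)$ if $S$ is independent, and $-\infty$ otherwise, is a substitutable valuation.
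\item[(b)] If $f$ is a substitutable valuation and $e\notin S$, then
$f(S+e)\le f(S)+f(\{e\})$. In particular, subsets of feasible sets are feasible.
\item[(c)] Let $f$ have the exchange property, and let $K\subseteq X$, $b\in\R^X$ and
$\gamma\in\R$. Then $S\mapsto f(S)+b(S)+\gamma$ has the exchange property. So do the
following functions of $S\subseteq X\setminus K$:
\[
f(S),\qquad f(S\cup K),\qquad \max_{J\subseteq K}f(S\cup J).
\]
\item[(d)] Let $f$ have the exchange property and let $\emptyset$ be feasible. Start
from $\emptyset$, and repeatedly add an element that increases $f$ the most, until no
element increases $f$. The resulting set maximizes $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $S,T$ be independent and $e\in S\setminus T$. It suffices to find an exchange
in which both $S'$ and $T'$ are independent. If $T+e$ is independent, take
$(S-e,T+e)$. Otherwise, $T+e$ contains a unique circuit $C$, and $e\in C$. Since $e$
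lies in the closure of $C-e$ but not in that of $S-e$, some $e'\in C-e$ lies outside
the closure of $S-e$. Then $e'\in T\setminus S$, and both $S-e+e'$ and $T+e-e'$ are
independent.

(b) If $S+e$ is feasible, apply the exchange property to $S+e$, $\emptyset$ and $e$.

(c) Only the last function, call it $h$, needs an argument. Given feasible $S,T$ and
$e\in S\setminus T$, choose $J,J'\subseteq K$ with $h(S)=f(S\cup J)$ and
$h(T)=f(T\cup J')$. The exchange property of $f$, applied to $S\cup J$, $T\cup J'$
and $e$, gives a pair $(S',T')$. Then $(S'\setminus K,T'\setminus K)$ has one of the
two forms required for $S$, $T$ and $e$; it has the first form if the exchange used
no $e'$ or used $e'\in K$. Moreover, $h(S'\setminus K)\ge f(S')$ and
$h(T'\setminus K)\ge f(T')$.

(d) We claim that the current set $T$ is always contained in a maximizer $S$. Suppose
that the algorithm adds $e\notin S$, and apply the exchange property to $T+e$, $S$
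and $e$. We cannot have $f(T)+f(S+e)\ge f(T+e)+f(S)$, because $f(T+e)>f(T)$. Hence
$f(T+e')+f(S+e-e')\ge f(T+e)+f(S)$ for some $e'\in S\setminus T$. As
$f(T+e')\le f(T+e)$, the set $S+e-e'$ is a maximizer containing $T+e$. When the
algorithm stops, let $S$ be a smallest maximizer containing $T$. If there were an
$e\in S\setminus T$, we would have $f(S)+f(T)\le f(S-e)+f(T+e)\le f(S-e)+f(T)$,
contradicting the choice of $S$. Thus $S=T$.
\end{proof}

\section{The Cost of Stability in Markets for Joint Projects}\label{sec:cos}

We consider agents who can undertake projects together. A project goes ahead only if
all of its participants take part in it.

\begin{definition}
A \emph{market} $\M$ consists of a set $I$ of agents, a set $E$ of projects, a
nonempty \emph{team} $T_e\subseteq I$ for each $e\in E$, and, for each $i\in I$, a
substitutable valuation $f_i$ on the subsets of $E_i=\{e\in E\mid i\in T_e\}$. The
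market is \emph{$k$-bounded} if all teams have size at most $k$. It is
\emph{$k$-sided} if the agents can be divided into $k$ types so that no team contains
two agents of the same type.
\end{definition}

Every $k$-sided market is $k$-bounded, and every market with $k$ agents is $k$-sided.
The \emph{welfare} of a set $S\subseteq E$ is $F(S)=\sum_{i\in I}f_i(S\cap E_i)$, and
we write $\OPT(\M)=\max_{S\subseteq E}F(S)$. Note that $\OPT(\M)\ge F(\emptyset)=0$.
The market defines a coalitional game $G_\M=(I,v)$, in which $v(C)$ is the largest
welfare of a set of projects whose teams all lie in $C$. Thus $v(I)=\OPT(\M)$.

Suppose that a center wants the agents to carry out a set $S^*$ of maximum welfare.
It announces \emph{transfers} $\pi_i\in\R^{E_i}$, where $\pi_{i,e}$ is the amount
that agent $i$ receives from her teammates if project $e$ goes ahead. The transfers
must be \emph{balanced}, i.e., $\sum_{i\in T_e}\pi_{i,e}=0$ for each $e$. If agent
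$i$ could choose her projects freely, she would obtain
\[
u_i(\pi)=\max_{S\subseteq E_i}\bigl(f_i(S)+\pi_i(S)\bigr).
\]
To make her content with $S^*$, the center pays her the difference between
$u_i(\pi)$ and what she obtains from $S^*\cap E_i$. As the transfers are balanced,
these payments add up to $\sum_i u_i(\pi)-\OPT(\M)$.

\begin{definition}
The \emph{cost of price stability} $\CoPS(\M)$ is the minimum of
$\sum_{i\in I}u_i(\pi)-\OPT(\M)$ over all balanced transfers $\pi$.
\end{definition}

Equivalently, $\OPT(\M)+\CoPS(\M)$ is the value of the linear program
\begin{align}
\min\ \sum_{i\in I}p_i\quad&\text{subject to:}\nonumber\\
p_i-\pi_i(S)&\ge f_i(S)\quad\text{for all $i\in I$ and all $S$ feasible for $f_i$},
\label{eq:lp1}\\
\sum_{i\in T_e}\pi_{i,e}&=0\quad\text{for all }e\in E.\label{eq:lp2}
\end{align}
To describe its dual, call a probability distribution $\lambda^i$ on the feasible
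sets of $f_i$ a \emph{lottery} for $i$. Its \emph{value} is
$\sum_S\lambda^i_Sf_i(S)$, and its vector of \emph{marginals} is
$\sum_S\lambda^i_S\one_S$. A \emph{fractional outcome} $(x,\lambda)$ consists of a
vector $x\in[0,1]^E$ and, for each agent $i$, a lottery $\lambda^i$ whose marginals
agree with $x$ on $E_i$. Its value is the sum of the values of these lotteries. Let
$\OPT^*(\M)$ be the largest value of a fractional outcome.

\begin{proposition}\label{prop:dual}
For any market $\M$, we have
$\CoS(G_\M)\le\CoPS(\M)=\OPT^*(\M)-\OPT(\M)$.
\end{proposition}

\begin{proof}
Associate a variable $\lambda^i_S\ge0$ with each constraint~\eqref{eq:lp1}, and a
free variable $x_e$ with each constraint~\eqref{eq:lp2}. The dual program maximizes
$\sum_{i,S}\lambda^i_Sf_i(S)$ subject to $\sum_S\lambda^i_S=1$ for all $i$ and
$\sum_{S\ni e}\lambda^i_S=x_e$ for all $e\in E_i$. Its feasible solutions are the
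fractional outcomes, so the equality follows from linear programming duality.

Now let $(p,\pi)$ be an optimal primal solution. Taking $S=\emptyset$
in~\eqref{eq:lp1} shows that $p\ge0$. Suppose that the teams of all projects in $S$
lie in a coalition $C$. Summing the constraints~\eqref{eq:lp1} for $S\cap E_i$ over
$i\in C$ and using~\eqref{eq:lp2}, we get $p(C)\ge F(S)$. Hence $p$ is stable in
$G_\M$, which proves the inequality.
\end{proof}

The following classical construction (see~\cite{Fur81,CL12}) shows that these costs
can be large.

\begin{example}\label{ex:plane}
Let $q=k-1$ be a prime power, and consider an affine plane of order $q$. The projects
are its $q^2$ points, the agents are its lines, and the team of a point consists of
the $k$ lines through it. The lines form $k$ parallel classes, so the market is
$k$-sided. Each agent values any single project at $1/k$ and cannot take part in two
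projects. Any two points lie on a common line, so $\OPT(\M)=1$. A stable payoff vector
satisfies $p(T_e)\ge1$ for every point $e$. Since each line has $q$ points, summing
these inequalities gives $q\cdot p(I)\ge q^2$. Therefore $\CoS(G_\M)\ge k-2$.
\end{example}

\subsection{Bounds on the Cost of Stability}\label{sec:bounds}

We will show that no $k$-sided market is more expensive to stabilize, relative to its
optimal welfare, than the one in Example~\ref{ex:plane}.

\begin{theorem}\label{thm:main}
For any $k$-sided market $\M$, we have
\[
\OPT^*(\M)\le(k-1)\,\OPT(\M).
\]
Consequently, $\CoS(G_\M)\le\CoPS(\M)\le(k-2)\,\OPT(\M)$, and these bounds are tight
whenever $k-1$ is a prime power. For any $k$-bounded market $\M$, we have
$\OPT^*(\M)\le(k-1+1/k)\,\OPT(\M)$.
\end{theorem}

The proof uses three lemmas. The first describes the support of an optimal lottery,
the second finds a project that is either unused or heavily used, and the third
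removes that project from the market.

\begin{lemma}\label{lem:blocks}
Let $f$ be a substitutable valuation on $2^X$, and let $y\in\R^X$ be the vector of
marginals of some lottery. Among the lotteries with marginals $y$, there is one of
maximum value, $\lambda$, for which we can find pairwise disjoint nonempty subsets of
$X$, called \emph{blocks}, with the following properties.
\begin{enumerate}
\item[(i)] For every block $B$, the number $y(B)$ is an integer.
\item[(ii)] If $z\in\R^X$ satisfies $z(B)=0$ for every block $B$, then
$z=\sum_S\mu_S\one_S$ for some real numbers $\mu_S$ with $\sum_S\mu_S=0$, where $S$
ranges over the support of $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a lottery \emph{optimal} if it has marginals $y$ and has maximum value subject
to this. Let $\mathcal D$ be the union of the supports of all optimal lotteries. By
averaging finitely many of them, we obtain an optimal lottery $\lambda$ whose support
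is exactly $\mathcal D$. Let $L$ be the linear span of the vectors $\one_S-\one_T$
with $S,T\in\mathcal D$. Call a vector of $L$ \emph{elementary} if it has the form
$\one_e$ or $\one_e-\one_{e'}$.

We claim that $L$ is spanned by its elementary vectors. We show, by induction on the
size of the symmetric difference $S\triangle T$, that $\one_S-\one_T$ lies in their
span for all $S,T\in\mathcal D$. This is clear if $S=T$. Otherwise, by symmetry, we
may assume that there is an $e\in S\setminus T$. Let $(S',T')$ be the pair given by
the exchange property. Take weight $\eps=\min\{\lambda_S,\lambda_T\}$ away from each
of $S$ and $T$, and add it to each of $S'$ and $T'$. This preserves the marginals and
does not decrease the value. The new lottery is therefore optimal, and so
$S'\in\mathcal D$. It follows that $\one_S-\one_{S'}$ is an elementary vector of $L$.
Since $|S'\triangle T|<|S\triangle T|$, the inductive hypothesis applies to
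$\one_{S'}-\one_T$, and the claim follows.

Form a graph on $X$ by joining $e$ and $e'$ whenever $\one_e-\one_{e'}\in L$, and
mark $e$ whenever $\one_e\in L$. Let the blocks be the connected components that have
no marked vertex. On a block $B$, the elementary vectors span the vectors that are
supported on $B$ and sum to zero. On any other component, they span all vectors
supported on that component. Hence
\[
L=\{z\in\R^X\mid z(B)=0\text{ for every block }B\},
\]
which gives (ii). It also shows that, for each block $B$, the integer $|S\cap B|$ is
the same for all $S\in\mathcal D$. As $y(B)=\sum_S\lambda_S|S\cap B|$, we obtain (i).
\end{proof}

For each agent $i$, let $Q_i$ be the set of all pairs $(y,\tau)\in\R^{E_i}\times\R$
such that some lottery for $i$ has marginals $y$ and value at least $\tau$. In other
words, $Q_i$ is the convex hull of the points $(\one_S,f_i(S))$, for $S$ feasible,
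plus the ray that decreases the last coordinate. Set
\[
Q=\{(x,t)\in\R^E\times\R^I\mid (x|_{E_i},t_i)\in Q_i\text{ for all }i\in I\}.
\]
Then $\OPT^*(\M)$ is the maximum of $t(I)$ over $Q$. The polyhedron $Q$ contains no
line, because $x$ is bounded and $t$ is bounded from above. Hence the maximum is
attained at a vertex, which we call an \emph{optimal vertex}.

\begin{lemma}\label{lem:large}
Suppose that $E\ne\emptyset$, and let $(x,t)$ be an optimal vertex of $Q$ with
$x_e>0$ for all $e\in E$. If $\M$ is $k$-sided, then $x_e\ge1/(k-1)$ for some $e$. If
$\M$ is $k$-bounded, then $x_e\ge1/k$ for some $e$.
\end{lemma}

\begin{proof}
For each agent $i$, apply Lemma~\ref{lem:blocks} to $f_i$ and $x|_{E_i}$. This gives
a lottery $\lambda^i$ and a family of blocks in $E_i$. Since $(x,t)$ is optimal, the
value of $\lambda^i$ is $t_i$. Since $x$ is positive, every block satisfies
$x(B)\ge1$. Put $m=|E|$, and assume that the lemma fails. We first show that the
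equations $z(B)=0$, one for each block of each agent, have a nonzero solution
$z\in\R^E$.

\begin{description}
\item[Case 1:] $\M$ is $k$-sided and $x_e<1/(k-1)$ for all $e$. Then every block has
at least $k$ elements. The sets $E_i$ of the agents of one type are pairwise
disjoint, and hence so are their blocks. Thus each type contributes at most $m/k$
equations. If there are fewer than $m$ equations in total, we are done. Otherwise,
there are exactly $m$, and the blocks of each type partition $E$. In this case the
equations of the first type add up to $z(E)=0$, and so do those of the second type.
The $m$ equations are therefore linearly dependent, and again there is a nonzero
solution.
\item[Case 2:] $\M$ is $k$-bounded and $x_e<1/k$ for all $e$. Then every block has at
least $k+1$ elements, while every project lies in at most $k$ blocks. There are at
most $km/(k+1)<m$ equations.
\end{description}

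Fix a nonzero solution $z$. By Lemma~\ref{lem:blocks}(ii), for each $i$ we can write
$z|_{E_i}=\sum_S\mu^i_S\one_S$, where the numbers $\mu^i_S$ sum to zero and vanish
outside the support of $\lambda^i$. Let $s_i=\sum_S\mu^i_Sf_i(S)$. For small
$\eps>0$, both $\lambda^i+\eps\mu^i$ and $\lambda^i-\eps\mu^i$ are lotteries. Their
marginals are $(x\pm\eps z)|_{E_i}$, and their values are $t_i\pm\eps s_i$. Hence
$(x,t)$ is the midpoint of the two distinct points $(x\pm\eps z,\,t\pm\eps s)$ of
$Q$, so it is not a vertex. This is a contradiction.
\end{proof}

We now describe two ways to remove a project $e$. Define its \emph{gain} as
\[
g=F(\{e\})=\sum_{i\in T_e}f_i(\{e\}).
\]
To \emph{delete} $e$, we restrict all valuations to the sets that do not contain $e$.
If $g>0$, we may instead \emph{defer} $e$. This means that we remove $e$ from $E$ and
give each agent $i\in T_e$ the new valuation
\begin{equation}\label{eq:defer}
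f'_i(S)=\max\bigl\{f_i(S)-g,\ \ f_i(S+e)-f_i(\{e\})\bigr\},
\qquad S\subseteq E_i-e.
\end{equation}
The other agents keep their valuations. Intuitively, the gain $g$ is credited to the
market in advance. Each member of the team must then either remain available for $e$
or repay all of $g$.

\begin{lemma}\label{lem:remove}
Let $\M$ be a $k$-bounded market, let $e$ be a project with gain $g$, and let
$(x,\lambda)$ be a fractional outcome of value $V$. Let $(x',\lambda')$ be obtained
by dropping the coordinate $x_e$ and removing $e$ from every set in every lottery.
\begin{enumerate}
\item[(a)] If $e$ is deleted, then $(x',\lambda')$ is a fractional outcome of the new
market. Its value is $V$ if $x_e=0$. If $x_e>0$, then $g$ is finite and the value is
at least $V-x_eg$.
\item[(b)] If $g>0$ and $e$ is deferred, then the result is a market, and
$(x',\lambda')$ is a fractional outcome of it with value at least
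$V-\bigl(k-(k-1)x_e\bigr)g$. Moreover, its welfare function $F'$ satisfies
\begin{equation}\label{eq:lift}
\max\{F(S),F(S+e)\}\ge F'(S)+g\qquad\text{for all }S\subseteq E-e.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The case $x_e=0$ is trivial. If $x_e>0$, each agent in $T_e$ has a feasible set
containing $e$, so $g$ is finite by Proposition~\ref{prop:basic}(b). The same
proposition gives $f_i(S-e)\ge f_i(S)-f_i(\{e\})$ whenever $e\in S$. Thus the value
of the lottery of $i\in T_e$ drops by at most $x_ef_i(\{e\})$, and these amounts add
up to $x_eg$.

(b) Let $i\in T_e$. As $g>0$, the number $f_i(\{e\})$ is finite. With
$b_{i,e}=g-f_i(\{e\})$, we can rewrite~\eqref{eq:defer} as
\begin{equation}\label{eq:defer2}
f'_i(S)=\max\{f_i(S),\ f_i(S+e)+b_{i,e}\}-g.
\end{equation}
By Proposition~\ref{prop:basic}(c), the function $f'_i$ has the exchange property.
Also, $f'_i(\emptyset)=\max\{-g,0\}=0$. Hence the result is a market.

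Let $S$ be a set in the support of $\lambda^i$. If $e\notin S$, which happens with
probability $1-x_e$, then $f'_i(S)\ge f_i(S)-g$. If $e\in S$, then
$f'_i(S-e)\ge f_i(S)-f_i(\{e\})$. In particular, all sets used by $\lambda'$ are
feasible, and the total value drops by at most
\[
\sum_{i\in T_e}\bigl((1-x_e)g+x_ef_i(\{e\})\bigr)
\le k(1-x_e)g+x_eg=\bigl(k-(k-1)x_e\bigr)g.
\]

It remains to prove~\eqref{eq:lift}. By~\eqref{eq:defer} and
Proposition~\ref{prop:basic}(b), for all $i\in T_e$ and $A\subseteq E_i-e$ we have
\begin{equation}\label{eq:sandwich}
f_i(A)-g\le f'_i(A)\le f_i(A).
\end{equation}
Fix $S\subseteq E-e$, and evaluate~\eqref{eq:defer} at $S\cap E_i$ for each
$i\in T_e$. If the second term attains the maximum for every $i\in T_e$, then
$F'(S)=F(S+e)-g$. Otherwise, some $j\in T_e$ has
$f'_j(S\cap E_j)=f_j(S\cap E_j)-g$. Applying the upper bound in~\eqref{eq:sandwich}
to the other members of the team, we get $F'(S)\le F(S)-g$. In both cases
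\eqref{eq:lift} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\beta=1/(k-1)$ for the statement on $k$-sided markets, and $\beta=1/k$ for the
statement on $k$-bounded markets. Let $\rho=k-(k-1)\beta$, so that $\rho=k-1$ and
$\rho=k-1+1/k$, respectively. We prove that $\OPT^*(\M)\le\rho\,\OPT(\M)$ by
induction on $|E|$. Both classes of markets are closed under deleting and deferring
projects, and for $E=\emptyset$ both sides are zero.

Suppose that $E\neq\emptyset$. Let $(x,t)$ be an optimal vertex of $Q$, and let
$(x,\lambda)$ be a corresponding fractional outcome of value $\OPT^*(\M)$. By
Lemma~\ref{lem:large}, there is a project $e$ with $x_e=0$ or $x_e\ge\beta$. Let $g$
be its gain.

If $x_e=0$ or $g\le0$, let $\M'$ be obtained by deleting $e$. By
Lemma~\ref{lem:remove}(a) and the inductive hypothesis,
\[
\OPT^*(\M)\le\OPT^*(\M')\le\rho\,\OPT(\M')\le\rho\,\OPT(\M).
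\]
Otherwise, $x_e\ge\beta$ and $g>0$, and we let $\M'$ be obtained by deferring $e$.
Then $k-(k-1)x_e\le\rho$, and~\eqref{eq:lift} gives $\OPT(\M)\ge\OPT(\M')+g$. By
Lemma~\ref{lem:remove}(b) and the inductive hypothesis,
\[
\OPT^*(\M)\le\OPT^*(\M')+\rho g\le\rho\bigl(\OPT(\M')+g\bigr)\le\rho\,\OPT(\M).
\]
This completes the induction. The bounds on $\CoS(G_\M)$ and $\CoPS(\M)$ follow from
Proposition~\ref{prop:dual}, and their tightness from Example~\ref{ex:plane}.
\end{proof}

\subsection{Algorithmic Properties}\label{sec:algo}

The induction above suggests an algorithm. Some care is needed, since the linear
programs are exponentially large, and since evaluating~\eqref{eq:defer} recursively
would take exponential time. We assume that the valuations are given by value
oracles, and that their finite values are integers of absolute value at most $U$.
Polynomial time means time polynomial in $|I|$, $|E|$ and $\log U$.

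We use the following consequence of the ellipsoid method~\cite[Chapter~6]{GLS88}.
Consider rational polyhedra that are defined by inequalities, or generated by points
and rays, each of polynomial encoding length. For such polyhedra, linear optimization
and separation reduce to each other in polynomial time. If the polyhedron contains no
line and the optimum is finite, an optimal vertex can be found as well.

\begin{theorem}\label{thm:algo}
There is a deterministic polynomial-time algorithm that, given a $k$-sided market
$\M$, finds optimal balanced transfers and a set $S\subseteq E$ with
$F(S)\ge\OPT^*(\M)/(k-1)$. The same holds for $k$-bounded markets, with $k-1+1/k$ in
place of $k-1$.
\end{theorem}

\begin{proof}
The constraints~\eqref{eq:lp1} can be separated by maximizing $f_i(S)+\pi_i(S)$ with
the greedy algorithm of Proposition~\ref{prop:basic}(d). This gives the transfers.

To find $S$, we make two passes. The \emph{forward pass} follows the proof of
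Theorem~\ref{thm:main}: while there are projects left, it computes an optimal vertex
for the current market and deletes or defers one project. Let $g_e$ be the gain of a
deferred project $e$ at the time when it was deferred. By Lemma~\ref{lem:remove}, we
have $\OPT^*(\M)\le\rho\sum_eg_e$, where the sum is over all deferred projects.

The \emph{backward pass} starts with $S=\emptyset$ and visits the deferred projects
in reverse order. At project $e$, it replaces $S$ by the better of $S$ and $S+e$, as
measured by the welfare in the market from which $e$ was deferred.
By~\eqref{eq:lift}, the final set has welfare at least $\sum_eg_e$ in $\M$, as
required.

We now bound the running time. Let $K$ be the set of projects deferred so far, and
let $K_i$ be the set of those whose team contains $i$. By~\eqref{eq:defer2} and
induction, the current valuation $\hat f_i$ of agent $i$ is given in terms of her
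original valuation by
\begin{equation}\label{eq:current}
\hat f_i(S)=\max_{J\subseteq K_i}\bigl(f_i(S\cup J)+b_i(J)\bigr)-\sum_{e\in K_i}g_e,
\end{equation}
where $b_{i,e}$ is the number used in~\eqref{eq:defer2} when $e$ was deferred. If
$f_i(S)=-\infty$, then $\hat f_i(S)=-\infty$. Otherwise, the maximum can be computed
greedily, by parts (c) and (d) of Proposition~\ref{prop:basic}. All finite values
that arise are integers. The backward pass shows that
$\sum_{e\in K}g_e\le\OPT(\M)\le|I|U$. Hence, by~\eqref{eq:sandwich}, every finite
value of $\hat f_i$ has absolute value at most $(|I|+1)U$. We thus have a
polynomial-time value oracle for every market that occurs.

Finally, consider the problem of maximizing $c\cdot y+\alpha\tau$ over the polyhedron
$Q_i$ of the current market. If $\alpha<0$, it is unbounded. If $\alpha\ge0$, it
amounts to maximizing the function that equals $c(S)+\alpha\hat f_i(S)$ on feasible
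sets and $-\infty$ elsewhere. This function has the exchange property, with the same
exchanges as $\hat f_i$, so the greedy algorithm applies. We can therefore separate
over each $Q_i$, hence over $Q$, and so find an optimal vertex of $Q$ in polynomial
time.
\end{proof}

\section{Weighted Matroid Intersection}\label{sec:matroids}

In this section, $M_1,\dots,M_k$ are matroids on a common ground set $E$, given by
independence oracles, and $w\in\R^E_{\ge0}$ is a vector of weights. A set is
\emph{common independent} if it is independent in every $M_i$. We associate with this
instance a market with agents $1,\dots,k$, in which every team consists of all $k$
agents. If $S$ is dependent in $M_i$, we set $f_i(S)=-\infty$. Otherwise, we set
$f_i(S)=w(S)$ for $i=1$ and $f_i(S)=0$ for $i\ge2$. By
Proposition~\ref{prop:basic}(a), this is a $k$-sided market. The welfare of $S$ is
$w(S)$ if $S$ is common independent, and $-\infty$ otherwise.

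\subsection{The Integrality Gap}

We can now settle the conjecture of Lee, Sviridenko and Vondr\'ak on matroid
intersection.

\begin{theorem}\label{thm:gap}
For any $k\ge2$ matroids $M_1,\dots,M_k$ on $E$ and any $w\in\R^E_{\ge0}$, there is a
common independent set $S$ with
\[
(k-1)\,w(S)\ \ge\ \max\{w\cdot x\mid x\in P(M_1)\cap\dots\cap P(M_k)\}.
\]
For rational weights, such a set can be found in deterministic polynomial time. The
factor $k-1$ is best possible whenever $k-1$ is a prime power.
\end{theorem}

\begin{proof}
Let $\M$ be the associated market, and let $x$ lie in all $k$ polytopes. By
Theorem~\ref{thm:edmonds}, each agent has a lottery with marginals $x$. The lottery
of agent $1$ has value $w\cdot x$, and the others have value $0$. Hence
$w\cdot x\le\OPT^*(\M)$. The first two claims now follow from
Theorems~\ref{thm:main} and~\ref{thm:algo}, after scaling rational weights to
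integers.

For the last claim, take the affine plane of Example~\ref{ex:plane} with unit
weights. Let a set of points be independent in $M_i$ if it meets every line of the
$i$th parallel class at most once. Every common independent set has at most one
element. On the other hand, the vector with all entries $1/q$ lies in every $P(M_i)$
and has weight $q=k-1$.
\end{proof}

Theorem~\ref{thm:gap} has an equivalent form that does not mention weights.

\begin{corollary}
If $x\in P(M_1)\cap\dots\cap P(M_k)$, then there is a random common independent set
that contains each $e\in E$ with probability exactly $x_e/(k-1)$. In particular, if
$E$ is a union of $d$ independent sets in each $M_i$, then $E$ has a fractional cover
by common independent sets of total weight $(k-1)d$.
\end{corollary}

\begin{proof}
Suppose that $x/(k-1)$ is not in the convex hull of the characteristic vectors of the
common independent sets. Then there is a $w\in\R^E$ with $w\cdot x>(k-1)w(S)$ for all
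common independent $S$. Replace the negative entries of $w$ by zeros. This does not
decrease $w\cdot x$, and it does not change $\max_Sw(S)$, because subsets of common
independent sets are common independent. We obtain a contradiction with
Theorem~\ref{thm:gap}. For the second claim, apply the first to the vector with all
entries $1/d$.
\end{proof}

\subsection{Approximating the Optimum in a Single Pass}\label{sec:stream}

The algorithm of Section~\ref{sec:algo} uses linear programming only to select the
next project. Suppose now that the order is imposed on us, as it is when the elements
arrive in a stream. Fix $\delta\in[0,1)$ and consider the following rule. When $e$
arrives, compute its gain $g_e$ in the current market. If $g_e>\delta w_e$, defer $e$
and store it; otherwise, delete it.

For matroids, this rule has an explicit form. Loops have gain $-\infty$ and are always
deleted, so assume that there are none. Let $K$ be the set of stored elements. Each
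$h\in K$ carries a number $c_{i,h}$ for each matroid $M_i$. When $e$ arrives, put
\begin{align*}
\theta_{i,e}={}&\max\{c_i(J)\mid J\subseteq K,\ J\text{ independent in }M_i\}\\
&-\max\{c_i(J)\mid J\subseteq K,\ J+e\text{ independent in }M_i\}.
\end{align*}
Then $g_e=w_e-\sum_i\theta_{i,e}$, and if $e$ is stored, it receives the numbers
$c_{i,e}=\theta_{i,e}+g_e$. To see this, set $c_{i,h}=f_i(\{h\})+b_{i,h}$
in~\eqref{eq:current}. As $\hat f_i(\emptyset)=0$, we get
$\hat f_i(\{e\})=f_i(\{e\})-\theta_{i,e}$, and both formulas follow.

This is the basic local-ratio rule of Garg, Jordan and Svensson~\cite{GJS23}. They
showed, using matroid kernels, that for $k=2$ the stored elements contain a
$2$-approximate solution, and they conjectured that in general the stored elements
contain a $k$-approximate solution. The backward pass finds such a solution for
every~$k$.

\begin{theorem}\label{thm:stream}
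For any order of arrival, the stored elements contain a common independent set whose
weight is at least $(1-\delta)/k$ times the optimum. For integer weights, this set
can be computed in polynomial time from the stored data. If $\delta>0$, all weights
lie in $[1,W]$, and $M_1$ has rank $r$, then at most
$r\bigl(1+\log_{1+\delta}(W/\delta)\bigr)$ elements are stored.
\end{theorem}

\begin{proof}
Let $S^*$ be an optimal solution, and view it as a fractional outcome in which every
lottery is deterministic. We follow this outcome through the stream using
Lemma~\ref{lem:remove}. Its value is $w(S^*)$ at the beginning and $0$ at the end.
Deleting $e$ does not change the value if $e\notin S^*$, and decreases it by at most
$g_e\le\delta w_e$ if $e\in S^*$. Deferring $e$ decreases it by at most $kg_e$. Hence
the final set $K$ of stored elements satisfies
\[
(1-\delta)\,w(S^*)\le k\sum_{e\in K}g_e.
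\]
The backward pass from the proof of Theorem~\ref{thm:algo} finds a common independent
subset of $K$ of weight at least $\sum_{e\in K}g_e$. By~\eqref{eq:current}, it only
queries subsets of $K$.

It remains to bound $|K|$. Since all $\theta_{i,e}$ are nonnegative, every $e\in K$
satisfies $\delta<g_e\le c_{1,e}\le w_e\le W$, and also
\[
c_{1,e}>\theta_{1,e}+\delta w_e\ge(1+\delta)\theta_{1,e}.
\]
We claim that, for every $y>0$, the set
$\{e\in K\mid y\le c_{1,e}<(1+\delta)y\}$ is independent in $M_1$. Suppose that it
contains a circuit $C$, and let $e$ be the last element of $C$ to arrive. Let $J$
attain the second maximum in the definition of $\theta_{1,e}$. The element $e$ lies
in the closure of $C-e$ but not in that of $J$, so some $h\in C-e$ lies outside the
closure of $J$. Then $J+h$ is independent, and thus $\theta_{1,e}\ge c_{1,h}\ge y$.
This gives $c_{1,e}>(1+\delta)y$, a contradiction. Finally, $[\delta,W]$ is covered
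by at most $1+\log_{1+\delta}(W/\delta)$ intervals of the form $[y,(1+\delta)y)$, and
each of them accounts for at most $r$ elements.
\end{proof}

\section{Related Work}\label{sec:related}

The cost of stability is due to Bachrach et al.~\cite{cos}.
Proposition~\ref{prop:dual} is the counterpart of their linear program for our
markets, and the plan of Lemmas~\ref{lem:blocks} and~\ref{lem:large} resembles their
proof of the bound $(\sqrt n-1)v(I)$ for super-additive games with $n$ agents. They
use super-additivity to move dual weight from two disjoint coalitions to their union;
we use the exchange property for a similar step. Markets for joint ventures with balanced
transfers were studied by Hatfield and Kominers~\cite{HK15} in a continuous setting.
The structure described in Lemma~\ref{lem:blocks} is well known in discrete convex
analysis, and for $k=2$ the first part of Theorem~\ref{thm:main} is a form of
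Murota's intersection theorem~\cite{Mur03}.

For partition matroids with unit capacities, Theorem~\ref{thm:gap} is a statement
about matchings in $k$-partite hypergraphs. It was proved by F\"uredi~\cite{Fur81}
for unit weights, and by F\"uredi, Kahn and Seymour~\cite{FKS93} for general weights.
Chan and Lau~\cite{CL12} made it algorithmic by combining vertex solutions with the
local-ratio method~\cite{BBFR04}, and Parekh and Pritchard~\cite{PP14} extended it to
arbitrary capacities. The counting in Lemma~\ref{lem:large}, including the linear
dependence between two types, comes from this line of work and from the unweighted
matroid bound in~\cite{LRS11}. The factor $k-(k-1)x_e$ of Lemma~\ref{lem:remove}
appears for hypergraphs in the work of Anegg, Angelidakis and
Zenklusen~\cite{AAZ21}.

For general matroids and weights, Linhares, Olver, Swamy and Zenklusen~\cite{LOSZ20}
settled the case $k=3$ by iterative refinement. Aharoni, Berger, Guo and
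Kotlar~\cite{ABGK25} relate the question to fractional colorings. The closest earlier
result is that of Cong and Zhao~\cite{CZ26}. They prove the bound $k-1+1/k$ for
$k$-matchoids, which is the other half of the conjecture in~\cite{LSV13}, and thereby
obtain the same bound for $k$-matroid intersection. When the valuations come from
weighted matroids, the statements on $k$-bounded markets in Theorems~\ref{thm:main}
and~\ref{thm:algo} are their result; we add only the extension to substitutable
valuations. Local search gives a $(k-1+\eps)$-approximation for weighted $k$-matroid
intersection~\cite{LSV10}, and better ratios are known for large $k$~\cite{ST25}.
These guarantees are relative to the integral optimum, so they do not bound the
integrality gap.

As noted in Section~\ref{sec:stream}, for matroids the update~\eqref{eq:defer}
coincides with that of Garg, Jordan and Svensson~\cite{GJS23}, which extends the
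matching algorithm of Paz and Schwartzman~\cite{PS17}. Treating this update as an
operation on substitutable valuations has two benefits. It gives
inequality~\eqref{eq:lift} for any number of matroids, and it lets us solve the
relaxation afresh after every step.

\section{Conclusion}\label{sec:concl}

We have shown that a $k$-sided market with substitutable valuations can be stabilized
by a subsidy of at most $k-2$ times its optimal welfare. As a consequence, the natural
relaxation of weighted $k$-matroid intersection has integrality gap at most $k-1$.
The gap is exactly $k-1$ whenever $k-1$ is a prime power, and a solution that
achieves the bound can be found in polynomial time.

Several questions remain. First, our lower bound requires an affine plane of order
$k-1$, so we do not determine the exact gap when no such plane exists; the first such
case is $k=7$. Second, our algorithm calls the ellipsoid method once for every project,
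and it would be desirable to obtain the same guarantee by a combinatorial algorithm.
Finally, the inequalities in Lemma~\ref{lem:remove} use only
Proposition~\ref{prop:basic}(b). Deferring projects may therefore be useful for other
classes of valuations that are closed under the operation~\eqref{eq:defer}.

\end{document}
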